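\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ct}{{\mathcal T}}
\newcommand{\cz}{{\mathcal Z}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cd}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D}^{\rm b}}
\newcommand{\Kb}{\mathsf{K}^{\rm b}}
\newcommand{\Dfd}{\mathsf{D}_{\rm fd}}
\newcommand{\Dsg}{\mathsf{D}_{\rm sg}}
\renewcommand{\mod}{\operatorname{\mathsf{mod}}}
\newcommand{\proj}{\operatorname{\mathsf{proj}}}
\newcommand{\per}{\operatorname{\mathsf{per}}}
\newcommand{\add}{\operatorname{\mathsf{add}}}
\newcommand{\thick}{\operatorname{\mathsf{thick}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
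\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}

\begin{document}

\title[Silting reductions of algebras of finite global dimension]{Silting reductions of algebras of finite global dimension and Kn\"orrer type equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which finite-dimensional algebras over an algebraically closed field are factor algebras of finite-dimensional algebras of finite global dimension, and which connective dg algebras are silting reductions of them. In characteristic zero this gives the converse of a theorem of Lenzing from 1969. As an application, a complete normal complex surface singularity has the singularity category of a finite-dimensional algebra if and only if it is rational. This extends the equivalences of Kn\"orrer and Kalck--Karmazyn for cyclic quotient surface singularities. We also obtain such equivalences for isolated quotient singularities of any dimension and for cluster categories of rigid Jacobi-finite quivers with potential.
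\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Finite-dimensional algebras of finite global dimension play the part of smooth projective varieties in representation theory, and it is a basic problem to know which other algebras and categories can be obtained from them. By a theorem of Auslander \cite{Au}, every finite-dimensional algebra has the form $e\Gamma e$ for such an algebra $\Gamma$ and an idempotent $e$. Factor algebras behave differently. Those of hereditary algebras were described in the 1950s \cite{ENN,JN}. For arbitrary finite global dimension, Lenzing \cite{Le} found an obstruction: any factor algebra $A$ of $\Gamma$ satisfies
\begin{equation}\label{Lenzing}
\rad A\subset[A,A],
\end{equation}
where $[A,A]$ is the span of the commutators. This condition is the source of the no loop theorem \cite{Ig} and of its strong form \cite{ILP}.

In this paper we solve the problem for factor algebras, and also its derived version, by means of the silting reduction of Iyama and Yang \cite{IY}. We work over an algebraically closed field $k$. For a ring $A$, let $NK_1(A)$ be Bass's group, the kernel of the map $K_1(A[t])\to K_1(A)$ given by $t\mapsto0$. Our first main result shows in particular that, in characteristic zero, Lenzing's obstruction is the only one.

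\begin{theorem}[Theorem \ref{factor}]\label{main1}
A finite-dimensional algebra $A$ is a factor algebra of a finite-dimensional algebra of finite global dimension if and only if $NK_1(A)=0$. If $k$ has characteristic zero, this is equivalent to $\rad A\subset[A,A]$.
\end{theorem}

The derived counterpart of the factor algebra $\Gamma/\Gamma e\Gamma$ is the \emph{silting reduction} $\Kb(\proj\Gamma)/\thick(e\Gamma)$. It is the perfect derived category of a connective differential graded (=dg) algebra \cite{KY}. The second main result says which dg algebras occur.

\begin{theorem}[Theorem \ref{derived}]\label{main2}
For a connective dg algebra $B$, the following conditions are equivalent.
\begin{itemize}
\item[(a)] There are a finite-dimensional algebra $\Gamma$ of finite global dimension, an idempotent $e\in\Gamma$ and a triangle equivalence
\[\Kb(\proj\Gamma)/\thick(e\Gamma)\xrightarrow{\ \simeq\ }\per B\]
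sending $\Gamma$ to $B$.
\item[(b)] $H^0B$ is finite-dimensional, $\Dfd(B)\subset\per B$ and $NK_1(H^0B)=0$.
\end{itemize}
\end{theorem}

Thus these dg algebras have smooth categorical compactifications given by ordinary algebras. For general dg algebras of finite type, smooth compactifications need not exist, by Efimov \cite{Ef}.

Our main application concerns the singularity category $\Dsg(R)=\Db(\mod R)/\Kb(\proj R)$. Kn\"orrer's periodicity \cite{Kn} identifies the singularity category of the surface singularity $uv=z^n$ with that of the finite-dimensional algebra $\C[z]/(z^n)$. Kalck and Karmazyn \cite{KK} extended this to all cyclic quotient surface singularities by allowing noncommutative local algebras, and they found K-theoretic obstructions to generalising their theorem. A geometric form of their result is given in \cite{KKS}, and further obstructions, coming from the no loop theorem, are given in \cite{KKP}. To our knowledge it has remained open which surface singularities admit a Kn\"orrer type equivalence with some finite-dimensional algebra. We settle this question.

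\begin{theorem}[Theorems \ref{surface} and \ref{quotient}, Corollary \ref{cluster}]\label{main3}
Let $k=\C$.
\begin{itemize}
\item[(a)] Let $R$ be a complete normal surface singularity. There is a finite-dimensional algebra $\Lambda$ with a triangle equivalence $\Dsg(R)\simeq\Dsg(\Lambda)$ if and only if $R$ is rational.
\item[(b)] Such an algebra $\Lambda$ exists for $R=\C[[x_1,\dots,x_d]]^G$ whenever $G\subset{\rm GL}_d(\C)$ is a finite group acting freely on $\C^d\setminus\{0\}$.
\item[(c)] The cluster category of a rigid Jacobi-finite quiver with potential is the singularity category of a finite-dimensional algebra.
\end{itemize}
\end{theorem}

Part (a) includes the Kleinian singularities of types $D$ and $E$ and the rational singularities which are not quotient singularities. Our algebras $\Lambda$ are much larger than those of \cite{KK}, and we do not claim that they are local or Gorenstein. We also do not decide whether \eqref{Lenzing} implies $NK_1(A)=0$ in positive characteristic.

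The proofs rest on the realisation in \cite{IY} of a silting reduction $\ct/\thick P$ as a subfactor category of $\ct$; the two-term case, which is the one we need most, is closely related to Jasso's reduction \cite{Ja}. It has the following consequence. If a morphism between summands of a silting object has presilting cone, then its formal inverse is represented by an actual endomorphism of another silting object of the \emph{same} category. So we can invert it without losing smoothness or properness. In Section \ref{s:frames} we combine this with gluing of dg algebras \cite{LS,Or} to amalgamate subalgebras of matrix algebras over $H^0B$. In Section \ref{s:factor} we show that amalgamation can exchange a product of matrices $vu$ for $uv$. This is the elementary move of Williams's strong shift equivalence \cite{Wi}, and the obstruction to reducing a nilpotent matrix to zero by such moves lies in $NK_1$, as shown by Boyle and Schmieding \cite{BS}. Theorem \ref{main2} is proved in Section \ref{s:derived}. Theorem \ref{main3} is deduced in Section \ref{s:sing} by comparing two noncommutative resolutions, as in \cite{KK,KY}.

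\section{Preliminaries}

This section collects the facts on silting objects, dg algebras and the group $NK_1$ that are needed later.

\subsection{Conventions}
The field $k$ is algebraically closed, and $\otimes$ means $\otimes_k$. Modules are right modules and subalgebras contain the identity. For subspaces $E_1,E_2$ of an algebra, $E_1E_2$ is the span of the products. For an object $X$ of a triangulated category, $\add X$ consists of the summands of finite direct sums of copies of $X$, and $\thick X$ is the thick subcategory generated by $X$. The category of extensions of objects of $\mathcal Y$ by objects of $\mathcal X$ is written $\mathcal X*\mathcal Y$.

\subsection{Silting objects and silting reduction}\label{ss:silting}
An object $P$ of a triangulated category $\ct$ is \emph{presilting} if $\Hom(P,P[i])=0$ for all $i>0$, and \emph{silting} if moreover $\thick P=\ct$. Let $T$ be silting. By \cite[Proposition 2.8]{IY}, each object lies in $\add T[a]*\add T[a+1]*\cdots*\add T[b]$ for some $a\le b$, and
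\begin{equation}\label{coheart}
\add T=\{X\in\ct\mid\Hom(T,X[i])=0=\Hom(X,T[i])\text{ for all }i>0\}.
\end{equation}
Suppose that $\ct$ is Hom-finite and $T=M\oplus N$. Take triangles $N\to M'\to N'\to N[1]$ and $N''\to M''\to N\to N''[1]$ given by a left and a right $(\add M)$-approximation of $N$. The \emph{left mutation} $M\oplus N'$ and the \emph{right mutation} $M\oplus N''$ are silting \cite[Theorem 2.31]{AI}.

\begin{theorem}[{\cite[Theorem 3.1]{IY}}]\label{IY}
Assume that $\bigoplus_i\Hom(X,Y[i])$ is finite-dimensional for all $X,Y\in\ct$. Let $P$ be presilting and put
\[\cz=\{X\in\ct\mid\Hom(P,X[i])=0=\Hom(X,P[i])\text{ for all }i>0\}.\]
Then the quotient functor induces an equivalence $\cz/[P]\to\ct/\thick P$, where $[P]$ is the ideal of morphisms factoring through $\add P$.
\end{theorem}

\subsection{Dg algebras}\label{ss:dg}
For a dg algebra $G$, let $\cd(G)$ be its derived category \cite{Ke1}, let $\per G=\thick G$, and let $\Dfd(G)$ consist of the dg modules with finite-dimensional total cohomology. We write $\cHom$ for the complex of morphisms. We call $G$ \emph{connective} if $H^iG=0$ for $i>0$, \emph{proper} if $G\in\Dfd(G)$, and \emph{smooth} if $G$ is a perfect bimodule over itself. We use the following standard facts, see \cite[Section 3]{LS} and \cite{Or}.
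\begin{itemize}
\item Smoothness and properness are invariant under derived Morita equivalence. If $G$ is smooth, then $\Dfd(G)\subset\per G$.
\item If $G_1$ and $G_2$ are smooth and proper and $X$ is a perfect $G_1$-$G_2$-bimodule, then $\left(\begin{smallmatrix}G_1&X\\0&G_2\end{smallmatrix}\right)$ is smooth and proper.
\item A finite-dimensional algebra is smooth if and only if it has finite global dimension.
\end{itemize}

Let $B$ be connective. Then $B$ is a silting object of $\per B$, and $\cd(B)$ has a standard t-structure whose heart is the category of $H^0B$-modules. Assume that $H^0B$ is finite-dimensional. Then $\Dfd(B)$ is the triangulated subcategory generated by the simple $H^0B$-modules. If moreover $\Dfd(B)\subset\per B$, then all $H^iB$ are finite-dimensional. Indeed, the top cohomology of a perfect module is finitely generated over $H^0B$, so inductively all truncations $\tau_{\le i}B$ are perfect.

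\subsection{The group $NK_1$}
Let $A$ be a finite-dimensional algebra with radical $J$. We need two classical results \cite[Chapter XII]{Ba}. First, $NK_1(A)=0$ if $A$ has finite global dimension. Secondly, $NK_1(A)$ is isomorphic to the group ${\rm Nil}_0(A)$. This is the Grothendieck group of the exact category of pairs $(V,x)$, with $V\in\proj A$ and $x\in\End_A(V)$ nilpotent, modulo the classes of the pairs $(V,0)$. The next two lemmas are known, and we include short proofs.

\begin{lemma}\label{NK}
\begin{itemize}
\item[(a)] Every element of $NK_1(A)$ is the class of a unit in $1+tJ[t]$. Hence the condition $NK_1(A)=0$ passes to factor algebras.
\item[(b)] If $k$ has characteristic zero and $J\subset[A,A]$, then $NK_1(A)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Since $NK_1(A/J)=0$ and elementary matrices lift, an element of $NK_1(A)$ is represented by a matrix congruent to $1$ modulo the nilpotent ideal $J[t]$. Row and column operations replace it by a unit $u\in1+J[t]$. As $u(0)$ has trivial class, $u(0)^{-1}u$ is as required. Such units lift along surjections of finite-dimensional algebras.

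(b) Consider the nilpotent Lie algebra $\mathfrak g=tJ[t]$. By the Malcev correspondence, $\exp\colon\mathfrak g\to1+\mathfrak g$ induces an isomorphism from $\mathfrak g/[\mathfrak g,\mathfrak g]$ to the abelianisation of $1+\mathfrak g$. So $\theta(y)=[\exp y]$ defines an additive surjection $\mathfrak g\to NK_1(A)$. For a unit $u\in A$ we have $uy=u(yu)u^{-1}$, and hence $\theta(uy-yu)=0$. Every element of $A$ is a sum of two units, so $\theta$ vanishes on $[A,\mathfrak g]$. Write $A=A_0\oplus J$ with a semisimple subalgebra $A_0$. Then $[A,A]=[A_0,A_0]\oplus[A,J]$, so our assumption gives $J=[A,J]$. Thus $\mathfrak g=[A,\mathfrak g]$ and $\theta=0$.
\end{proof}

\emph{Strong shift equivalence} is the equivalence relation $\sim$ on square matrices over $A$ generated by $uv\sim vu$, where $u$ and $v$ are rectangular matrices.

\begin{lemma}[cf.\ \cite{BS}]\label{SSE}
If $NK_1(A)=0$, then every nilpotent matrix over $A$ is strong shift equivalent to a zero matrix.
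\end{lemma}

\begin{proof}
Define $\sim$ in the same way for nilpotent endomorphisms in $\proj A$. A chain of such equivalences gives a chain of matrices after extending all maps by zero to free modules. The classes form a commutative monoid $\mathcal M$ under $\oplus$, in which all zero maps represent the neutral element. We have
\[\begin{pmatrix}x&c\\0&y\end{pmatrix}=\begin{pmatrix}1&0\\0&y\end{pmatrix}\begin{pmatrix}x&c\\0&1\end{pmatrix}\sim\begin{pmatrix}x&c\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&y\end{pmatrix}=\begin{pmatrix}x&cy\\0&y\end{pmatrix}.\]
Since $y$ is nilpotent, iteration shows that the class in $\mathcal M$ is additive on short exact sequences. If $x^r=0$, then $(V,x)$ is a quotient of $(V[t]/t^rV[t],t)$, which is an iterated extension of copies of $(V,0)$. So $\mathcal M$ is a group. It is therefore a quotient of ${\rm Nil}_0(A)=0$.
\end{proof}

\section{Amalgamation by silting reduction}\label{s:frames}

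Throughout this section $B$ is a connective dg algebra such that each $H^iB$ is finite-dimensional, and $A=H^0B$. Thus $\per B$ is Hom-finite and Krull--Schmidt, and $\End(B^n)=M_n(A)$. We study those subalgebras of $M_n(A)$ which come from smooth proper connective dg algebras.

\subsection{Frames and realisable subalgebras}\label{ss:frames}
A \emph{frame} is a pair $(G,U)$, where $G$ is a smooth proper connective dg algebra and $U$ is a dg $G$-$B$-bimodule which is perfect over $B$. It gives a functor
\[F=-\Lotimes_GU\colon\cd(G)\to\cd(B).\]
The \emph{image} of the frame is the image of $H^0G\to\End_{\cd(B)}(U)$. The frame is \emph{classical} if $G$ is concentrated in degree zero, that is, $G$ is a finite-dimensional algebra of finite global dimension. A frame $(G',U')$ \emph{refines} $(G,U)$ if its functor is isomorphic to $F\Phi$ for a triangle functor $\Phi\colon\cd(G')\to\cd(G)$ with a fully faithful right adjoint. This relation is transitive.

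For example, let $T$ be a silting object of $\per G$, chosen homotopically projective. Then $(\cHom_G(T,T),FT)$ is a frame refining $(G,U)$, and its image is the image of $\End(T)\to\End(FT)$. We call this \emph{passing to $T$}.

Morphisms between direct summands of $U$ are regarded as endomorphisms of $U$, by extension by zero. Note that idempotents of the image lift to the finite-dimensional algebra $H^0G$. We call a subalgebra $E\subset M_n(A)$ \emph{realisable} if there is a frame $(G,U)$ with a decomposition $U\simeq B^n\oplus V$ in $\cd(B)$ whose image contains $E$. The main result of this section is the following.

\begin{theorem}\label{closed}
The sets $\RR_n$ of realisable subalgebras of $M_n(A)$, $n\ge1$, have the following properties.
\begin{itemize}
\item[(R1)] $\RR_n$ contains $k$, and is closed under taking subalgebras and under conjugation by permutation matrices.
\item[(R2)] If $E\in\RR_1$, then $M_n(E)\in\RR_n$. If $E\in\RR_{m+n}$ contains $\epsilon=\left(\begin{smallmatrix}1_m&0\\0&0\end{smallmatrix}\right)$, then $\epsilon E\epsilon\in\RR_m$.
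\item[(R3)] If $E_1\in\RR_m$ and $E_2\in\RR_n$, then $\left(\begin{smallmatrix}E_1&M_{m\times n}(A)\\0&E_2\end{smallmatrix}\right)\in\RR_{m+n}$.
\item[(R4)] If $E_1,E_2\in\RR_n$ and $E_1E_2\subset E_1+E_2$, then the subalgebra generated by $E_1$ and $E_2$ belongs to $\RR_n$.
\end{itemize}
\end{theorem}

The essential property is (R4). Its proof occupies the next two subsections.

\subsection{Inverting a morphism}
The endomorphism algebra of a silting complex over an algebra of finite global dimension may have infinite global dimension \cite{BZ}. We avoid this difficulty by turning silting objects into tilting objects in a larger category. A different construction with a similar purpose appears in \cite{CT}.

\begin{proposition}\label{classical}
Every frame $(G,U)$ has a classical refinement $(\Gamma,U')$ with an isomorphism $U'\simeq U$ in $\cd(B)$ which identifies the two images.
\end{proposition}

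\begin{proof}
Take $m\ge0$ with $H^iG=0$ for $i<-m$. We use induction on $m$. If $m=0$, we transport $U$ along the quasi-isomorphisms $G\leftarrow\tau_{\le0}G\to H^0G$.

Let $m\ge1$. The dg algebra $G^+=\left(\begin{smallmatrix}G&G\\0&k\end{smallmatrix}\right)$ is smooth, proper and connective. Let $T$ and $C$ be its first and second rows. The complexes of morphisms $T\to T$, $C\to T$, $C\to C$ and $T\to C$ are $G$, $G$, $k$ and $0$ respectively. Derived induction along the projection $G^+\to G$ is a functor $\Phi$ with $\Phi T=G$ and $\Phi C=0$. The $G^+$-module $G$ is the cone of $G\otimes C\to T$, so $G\Lotimes_{G^+}G\simeq G$, and the right adjoint of $\Phi$ is fully faithful. Hence $(G^+,U)$ refines $(G,U)$.

Put $W=\Hom(C,T)=H^0G$ and complete the evaluation map to a triangle
\[W\otimes C\to T\to T'\to W\otimes C[1].\]
The following facts are immediate from the long exact sequences.
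\begin{itemize}
\item $\Hom(C,T'[i])$ is $H^iG$ for $i<0$ and is zero for $i\ge0$.
\item $\Hom(T',C[i])=0$ for $i\neq1$.
\item $\Hom(T,T'[i])=H^iG$ for all $i$.
\end{itemize}
Let $\mu_i\colon\Hom(T,T'[i])\to\Hom(W\otimes C,T'[i])$ be the restriction map. For $i\ge0$ its target vanishes. For $i<0$ it is the map $H^iG\to\Hom_k(H^0G,H^iG)$ given by multiplication, which is injective. The exact sequences
\[0\to\operatorname{Cok}\mu_{i-1}\to\Hom(T',T'[i])\to\operatorname{Ker}\mu_i\to0\]
now show that $\Hom(T',T'[i])=0$ unless $1-m\le i\le0$, and that $\End(T')\to\Hom(T,T')=H^0G$ is surjective.

Therefore $T^+=T'\oplus C[1]$ is a silting object of $\per G^+$ with $\Hom(T^+,T^+[i])=0$ for $i<1-m$. Moreover $\Phi T^+\simeq G$, and $\Phi\colon\End(T^+)\to H^0G$ is surjective. We pass to $T^+$ and apply the induction hypothesis.
\end{proof}

The next result is where silting reduction enters.

\begin{proposition}\label{invert}
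Let $(G,U)$ be a frame and $H=H^0G$. Let $\epsilon_1,\epsilon_2\in H$ be idempotents and let $s\in\epsilon_1H\epsilon_2$. Assume that $s\colon\epsilon_2U\to\epsilon_1U$ is an isomorphism in $\cd(B)$ and that
\begin{equation}\label{rigid}
\epsilon_1H\epsilon_2=\epsilon_1Hs+sH\epsilon_2.
\end{equation}
Then there is a classical refinement $(\Gamma,U')$, with $U'\simeq U$ in $\cd(B)$, whose image contains the image of $(G,U)$ and the morphism $s^{-1}\colon\epsilon_1U\to\epsilon_2U$.
\end{proposition}

\begin{proof}
Let $\ct=\per G$, let $M_i$ be the summand of $G$ given by $\epsilon_i$, and let $P$ be the cone of $s\colon M_2\to M_1$. Then $FP=0$. For $M\in\add G$ we have $\Hom(M,P[i])=0$ for $i>0$ and $\Hom(M,P)=\Hom(M,M_1)/s\Hom(M,M_2)$. Hence $\Hom(P,P[i])=0$ for $i\ge2$, and
\[\Hom(P,P[1])=\operatorname{Cok}\bigl(\Hom(M_1,P)\to\Hom(M_2,P)\bigr)\]
vanishes by \eqref{rigid}. So $P$ is presilting.

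We form its Bongartz completion. Take a triangle
\[G\to Q\to P_0\xrightarrow{f}G[1]\]
with a right $(\add P)$-approximation $f$. Let $i>0$. Then $\Hom(P,Q[i])=0$ by the choice of $f$ and because $\Hom(P,G[j])=0$ for $j\ge2$. The triangle also gives $\Hom(Q,P[i])=0=\Hom(G,Q[i])$, and then $\Hom(Q,Q[i])=0$. So $P\oplus Q$ is silting, and $Q$ lies in the subcategory $\cz$ attached to $P$.

By Theorem \ref{IY}, the map
\[\End_\ct(Q)\to\End_{\ct/\thick P}(Q)\simeq\End_{\ct/\thick P}(G)\]
is surjective. The right hand side contains the image of $H$ and the inverse of $s$. The restriction of $F$ to $\ct$ factors through $\ct/\thick P$, and $F(P\oplus Q)\simeq U$. So it suffices to pass to $P\oplus Q$ and apply Proposition \ref{classical}.
\end{proof}

\subsection{Gluing two frames}
We can attach one frame to another along any bimodule of morphisms.

\begin{lemma}\label{glue}
Let $(G_1,U_1)$ and $(G_2,U_2)$ be frames and let $Y$ be an $H^0G_1$-$H^0G_2$-subbimodule of $\Hom_{\cd(B)}(U_2,U_1)$. Then there is a frame $(G,U_1\oplus U_2)$ with $H^0G=\left(\begin{smallmatrix}H^0G_1&Y\\0&H^0G_2\end{smallmatrix}\right)$, acting on $U_1\oplus U_2$ in the evident way.
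\end{lemma}

\begin{proof}
We may assume that $U_2$ is homotopically projective over $B$. Lift a finite free presentation of $Y$ to a morphism $X_1\to X_0$ of finitely generated free dg $G_1$-$G_2$-bimodules, and let $X$ be its cone. Then $X$ is perfect, $H^0X=Y$ and $H^iX=0$ for $i>0$. Cocycles representing the generators of $Y$ define a morphism $X_0\to\cHom_B(U_2,U_1)$. Its composition with $X_1\to X_0$ is null-homotopic, so it extends to $X$. This makes $U_1\oplus U_2$ a left dg module over $G=\left(\begin{smallmatrix}G_1&X\\0&G_2\end{smallmatrix}\right)$.
\end{proof}

The hypothesis of (R4) is not inherited by larger subalgebras. So we have to realise subalgebras exactly. This is the reason for allowing $U$ to be an arbitrary perfect module in the definition of a frame.

\begin{lemma}\label{exact}
Let $E\subset M_n(A)$ be realisable. Then there are a classical frame $(\Gamma,U)$, an idempotent $\epsilon\in\Gamma$ and an isomorphism $\epsilon U\simeq B^n$ such that the image of $\epsilon\Gamma\epsilon\to M_n(A)$ is equal to $E$.
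\end{lemma}

\begin{proof}
By Proposition \ref{classical} there are such data for which the image contains $E$. Let $\Lambda\subset\epsilon\Gamma\epsilon$ be the preimage of $E$. By Auslander's theorem \cite{Au}, we have $\Lambda=\epsilon'\Gamma'\epsilon'$ for a finite-dimensional algebra $\Gamma'$ of finite global dimension and an idempotent $\epsilon'$. The ordinary tensor product $Z=\Gamma'\epsilon'\otimes_\Lambda\epsilon\Gamma$ is a finite-dimensional $\Gamma'$-$\Gamma$-bimodule with $\epsilon'Z=\epsilon\Gamma$. It is perfect over $\Gamma$, since $\Gamma$ has finite global dimension. Thus $(\Gamma',Z\Lotimes_\Gamma U)$ and $\epsilon'$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
The frame $(k,B^n)$ realises $k$. If $(G,U)$ realises $E\subset A$, then passing to $G^n$ realises $M_n(E)$. The other parts of (R1) and (R2) follow from the definition. For (R3), apply Lemma \ref{glue} with $Y=\Hom(U_2,U_1)$.

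For (R4), take frames $(\Gamma_i,U_i)$ and idempotents $\epsilon_i$ for $E_i$ as in Lemma \ref{exact}. Let $s$ be the isomorphism $\epsilon_2U_2\simeq B^n\simeq\epsilon_1U_1$, and glue the two frames along $Y=\Gamma_1s\Gamma_2$. Then
\[\epsilon_1Y\epsilon_2=E_1sE_2=E_1s+sE_2,\]
which is \eqref{rigid}. Proposition \ref{invert} gives a frame whose image contains $E_1$ and $sE_2s^{-1}$, both acting on the summand $\epsilon_1U_1\simeq B^n$. So it realises the subalgebra they generate.
\end{proof}

\section{Factor algebras of algebras of finite global dimension}\label{s:factor}

In this section we prove the converse of Lenzing's theorem.

\begin{theorem}\label{factor}
For a finite-dimensional algebra $A$, consider the following conditions.
\begin{itemize}
\item[(a)] $A$ is a factor algebra of a finite-dimensional algebra of finite global dimension.
\item[(b)] $NK_1(A)=0$.
\item[(c)] $\rad A\subset[A,A]$.
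\end{itemize}
Then {\rm(a)}$\Leftrightarrow${\rm(b)}$\Rightarrow${\rm(c)}. In characteristic zero all three conditions are equivalent.
\end{theorem}

We deduce this from a statement on dg algebras, which is also needed in Section \ref{s:derived}. Let $B$ and $A=H^0B$ be as in Section \ref{s:frames}. A \emph{cover} of $B$ is a classical frame $(\Gamma,U)$ such that $U\simeq B$ in $\cd(B)$ and $\Gamma\to\End(U)\simeq A$ is surjective.

\begin{theorem}\label{cover}
If $NK_1(A)=0$, then $B$ has a cover.
\end{theorem}

\subsection{Realising the whole algebra}
Let $A$ be a finite-dimensional algebra. A family of sets $\RR_n$ of subalgebras of $M_n(A)$ is called \emph{closed} if it satisfies (R1)--(R4).

\begin{lemma}\label{rotate}
Let $\RR$ be a closed family, $u\in M_{m\times n}(A)$ and $v\in M_{n\times m}(A)$. If $k[vu]\in\RR_n$, then $k[uv]\in\RR_m$.
\end{lemma}

\begin{proof}
By (R1) and (R3), the algebras
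\[E_1=\begin{pmatrix}k[vu]&k[vu]v\\0&k\end{pmatrix}\quad\text{and}\quad E_2=\begin{pmatrix}k&0\\ku&k\end{pmatrix}\]
belong to $\RR_{n+m}$. The diagonal part of $E_2$ lies in $E_1$, and
\[E_1\begin{pmatrix}0&0\\u&0\end{pmatrix}=\begin{pmatrix}k[vu]vu&0\\ku&0\end{pmatrix}\subset E_1+E_2.\]
So (R4) applies. The lower right corner of the algebra generated by $E_1$ and $E_2$ contains $uv$, and we conclude by (R1) and (R2).
\end{proof}

\begin{proposition}\label{radical}
If $NK_1(A)=0$, then $k+\rad A\in\RR_1$ for every closed family $\RR$.
\end{proposition}

\begin{proof}
We use induction on $\dim A$. We may assume $\rad A\neq0$. Choose a non-zero ideal $I$ with $I^2=0$. By Lemmas \ref{SSE} and \ref{rotate}, we have $k+kz\in\RR_1$ for each $z\in I$. Applying (R4) to the elements of a basis of $I$ in turn, we get $k+I\in\RR_1$. Hence $k+M_n(I)\in\RR_n$ by (R2) and (R1). As $M_n(I)$ is an ideal of $M_n(A)$, property (R4) gives
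\begin{equation}\label{add ideal}
E\in\RR_n\ \Longrightarrow\ E+M_n(I)\in\RR_n.
\end{equation}

Let $\overline\RR_n$ consist of the subalgebras of $M_n(A/I)$ whose preimages belong to $\RR_n$. We claim that this family is closed. It contains the scalars and satisfies (R3) by \eqref{add ideal}. The other operations in (R1), (R2) and (R4) commute with taking preimages, and the hypothesis of (R4) passes to preimages. This proves the claim. Since $NK_1(A/I)=0$ by Lemma \ref{NK}(a), the induction hypothesis gives $k+\rad(A/I)\in\overline\RR_1$, which is the assertion.
\end{proof}

\begin{corollary}\label{whole}
If $A=H^0B$ satisfies $NK_1(A)=0$, then $A$ is realisable.
\end{corollary}

\begin{proof}
Write $B\simeq\bigoplus_{i=1}^nB_i^{m_i}$ with pairwise non-isomorphic indecomposable objects $B_i$. The image of the frame $(\prod_iM_{m_i}(k),\bigoplus_iB_i^{m_i})$ is a subalgebra $A_0$ with $A=A_0\oplus\rad A$. By Theorem \ref{closed} and Proposition \ref{radical}, $k+\rad A$ is realisable. Apply (R4) to these two subalgebras.
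\end{proof}

\subsection{The existence of covers}
Corollary \ref{whole} provides a frame on $B\oplus V$ whose image contains $\End(B)$. We now remove the summand $V$ by mutation.

\begin{lemma}\label{saturate}
Let $(G,B\oplus V)$ be a frame whose image contains $\End(B)$. Then there is a classical frame $(\Gamma,U')$ with $U'\simeq B\oplus V\oplus B^2$ whose image contains all morphisms from the first summand $B$ to $U'$ and all morphisms from $U'$ to this summand.
\end{lemma}

\begin{proof}
Put $U=B\oplus V$. Glue $(G,U)$ and $(k,B)$ along $Y=\Hom(B,U)$, and let $s\in Y$ be the identity map from the new copy of $B$ to the first one. Condition \eqref{rigid} holds, because the image of $(G,U)$ contains $\End(B)$. Proposition \ref{invert} gives a frame on $U\oplus B$ whose image contains $Ys^{-1}$ and $s^{-1}\End(B)$. These span all morphisms starting at the first summand.

Next glue $(k,B)$ and this frame along $\Hom(U\oplus B,B)$, and invert the identity map from the first copy of $B$ to the new one. Condition \eqref{rigid} holds for the same reason. The resulting image contains the previous one, all morphisms ending at the first summand, and all morphisms from the first summand to the new one.
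\end{proof}

\begin{lemma}\label{normalise}
Let $(\Gamma,U)$ be a classical frame with $\add U=\add B$ whose image is $\End(U)$. Then it is refined by a cover.
\end{lemma}

\begin{proof}
The functor $F\colon\proj\Gamma\to\add B$ is full. So it induces a bijection from the isomorphism classes of indecomposable projective modules that it does not annihilate to those of the indecomposable summands of $B$. Hence there is a projective generator $M$ with $FM\simeq B$. Pass to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
By Corollary \ref{whole} there is a frame $(G,B\oplus V)$ whose image contains $\End(B)$. For any such frame we can write $G\simeq M\oplus N$ with $FM=B$ and $FN=V$. If we pass to a left or right mutation which keeps $M$, the image still contains $\End(B)$.

A left mutation replaces $V$ by the cone of a morphism from $V$ to an object of $\add B$. If the top cohomology of $V$ is in positive degree, this lowers that degree. So we may assume $H^iV=0$ for $i>0$.

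Take $r\ge0$ with $\Hom(V,B[i])=0$ for $i>r$, and suppose $r\ge1$. By Lemma \ref{saturate}, after adding copies of $B$ to $V$, we may assume that $F\colon\Hom(M,N)\to\Hom(B,V)$ is surjective. Then $F$ sends a right $(\add M)$-approximation of $N$ to a right $(\add B)$-approximation $B'\to V$. So a right mutation replaces $V$ by the object $V'$ in a triangle
\[V'\to B'\to V\to V'[1].\]
Since $H^0B'\to H^0V$ is surjective, we have $H^iV'=0$ for $i>0$. Moreover $\Hom(V',B[i])=0$ for $i>r-1$. Repeating this step we reach $r=0$, and then $V\in\add B$ by \eqref{coheart}.

Apply Lemma \ref{saturate} once more. Now $U'\in\add B$, so every endomorphism of $U'$ is a sum of compositions $U'\to B\to U'$, and hence lies in the image. Lemma \ref{normalise} gives a cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
The implication (a)$\Rightarrow$(b) follows from Lemma \ref{NK}(a), and (b)$\Rightarrow$(a) is Theorem \ref{cover} for $B=A$. The implication (a)$\Rightarrow$(c) is Lenzing's theorem \cite{Le}, see also \cite[Section 1]{ILP}, since (c) passes to factor algebras. In characteristic zero, (c)$\Rightarrow$(b) is Lemma \ref{NK}(b).
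\end{proof}

\section{Dg algebras as silting reductions}\label{s:derived}

A cover of $B$ need not see the negative cohomology of $B$. In this section we show that finitely many corrections turn it into a silting reduction.

\begin{theorem}\label{derived}
For a connective dg algebra $B$, the conditions {\rm(a)} and {\rm(b)} of Theorem \ref{main2} are equivalent. If they hold, the equivalence in {\rm(a)} can be chosen to be induced by a dg $\Gamma$-$B$-bimodule.
\end{theorem}

\subsection{The defect of a frame}
Assume that $A=H^0B$ is finite-dimensional and $\Dfd(B)\subset\per B$. By Section \ref{ss:dg}, all $H^iB$ are finite-dimensional. Let $B_1,\dots,B_n$ be the indecomposable summands of $B$ up to isomorphism, chosen homotopically projective. Let $S_i$ be the simple top of $H^0B_i$. Then $\cHom_B(B_i,S_j)$ is quasi-isomorphic to $k$ if $i=j$ and is acyclic otherwise.

Let $(G,U)$ be a frame, with $U$ chosen homotopically projective as a bimodule. Then $F=-\otimes_GU$ and its right adjoint $\iota=\cHom_B(U,-)$ are dg functors preserving quasi-isomorphisms. Define a dg functor $K$ by
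\[K(N)=\operatorname{cone}(F\iota N\to N)[-1],\]
using the counit. We have $\iota S_i\in\Dfd(G)\subset\per G$, so $K(S_i)$ is perfect. Hence the \emph{defect}
\[\delta(G,U)=\sum_{i,j=1}^n\ \sum_{m\in\mathbb Z}\dim\Hom(K(S_i),S_j[m])\]
is finite. It vanishes if and only if all $K(S_i)$ are zero, because the top cohomology of a non-zero perfect module has a simple quotient. A refinement does not change the counit up to isomorphism, so it does not change the defect.

Now let $(\Gamma,U)$ be a cover. Let $P_i=e_i\Gamma$ be the indecomposable projective module with $FP_i\simeq B_i$. Choose an idempotent $e$ such that $\add e\Gamma$ consists of the projective modules annihilated by $F$. We have $H^m(\iota N)=H^mN$, on which $\Gamma$ acts through $A$. In particular $\iota S_i$ is the simple top of $P_i$. Let $Q_i\to\iota B_i$ be a minimal projective resolution. It is a complex of finitely generated projective modules in degrees $\le0$, and $Q_i^0=P_i$.

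\begin{lemma}\label{resolution}
Let $(\Gamma,U)$ be a cover, and let $d$ be an integer such that $H^mK(S_l)=0$ for all $l$ and all $m>d$.
\begin{itemize}
\item[(a)] The composition $FQ_i^0\to FQ_i\to B_i$ is an isomorphism, and $H^mK(B_i)=0$ for $m\ge0$.
\item[(b)] $H^mK(B_i)=0$ for $m>d$, and $H^dK(B_i)\to H^dK(S_i)$ is surjective.
\item[(c)] $Q_i^m\in\add e\Gamma$ for $d<m<0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By adjunction, the composition remains non-zero after composing with $B_i\to S_i$. Since $FQ_i^0\simeq B_i$, it is an isomorphism. Hence $K(B_i)\simeq F(Q_i/Q_i^0)$, which has cohomology only in negative degrees.

(b) Let $N$ be a dg $B$-module whose cohomology is finite-dimensional in each degree and zero in positive degrees. For each $r\ge1$, the module $\tau_{>-r}N$ is a finite extension of objects $S_l[m]$ with $m\ge0$, while $K(\tau_{\le-r}N)$ has cohomology only in degrees $\le1-r$. Taking $r$ large, we get $H^mK(N)=0$ for $m>d$. Apply this to $B_i$ and to the object $N$ in the triangle $N\to B_i\to S_i\to N[1]$.

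(c) For $m<0$ we have
\begin{equation}\label{multiplicity}
\Hom_\Gamma(Q_i^m,\iota S_j)\simeq\Hom(FQ_i,S_j[-m])\simeq\Hom(K(B_i),S_j[-m]).
\end{equation}
The first isomorphism comes from minimality and adjunction. The second is restriction, and is bijective since $\Hom(B_i,S_j[r])=0$ for $r>0$. By (b), the last space vanishes for $m>d$.
\end{proof}

\subsection{Reducing the defect}
The correction consists of a one-point extension followed by a silting reduction.

\begin{proposition}\label{reduce}
If $B$ has a cover of defect $\delta>0$, then it has a cover of defect $\delta-1$.
\end{proposition}

\begin{proof}
Let $(\Gamma,U)$ be a cover of defect $\delta$.

(i) We construct a complex $L$. Take $d$ maximal such that $H^dK(S_i)\neq0$ for some $i$, and fix this $i$. By Lemma \ref{resolution}(a) and (b), we have $d<0$. Choose a non-zero morphism $\xi\colon K(S_i)\to S_j[-d]$. Its composition with $K(B_i)\to K(S_i)$ is non-zero by Lemma \ref{resolution}(b), and so corresponds under \eqref{multiplicity} to a non-zero map $Q_i^d\to\iota S_j$. Choose a direct summand $P_j$ of $Q_i^d$ on which this map is non-zero, and consider the subcomplex
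\[L=(P_j\to Q_i^{d+1}\to\cdots\to Q_i^0)\subset Q_i.\]
Put $K_L=\operatorname{cone}(FL\to B_i)[-1]$. By Lemma \ref{resolution}(a) and (c),
\[K_L\simeq F(L/Q_i^0)\simeq B_j[-d].\]
Let $\kappa$ be the composition $K_L\to K(B_i)\to K(S_i)$. Since $L$ is a minimal complex, the morphism $L\to\iota S_j[-d]$ is non-zero, and so is its adjoint $FL\to S_j[-d]$. The restriction of the latter to $K_L$ is $\xi\kappa$. As $\Hom(B_i,S_j[-d])=0$, we obtain $\xi\kappa\neq0$.

(ii) We construct a frame of defect $\delta-1$. The chain map $L\to\iota B_i=\cHom_B(U,B_i)$ defines a frame
\[G=\begin{pmatrix}k&L\\0&\Gamma\end{pmatrix},\qquad U'=B_i\oplus U.\]
Let $F'$, $\iota'$ and $K'$ be its functors, and let $\omega\in G$ be the first diagonal idempotent. Every dg $G$-module $Z$ fits into an exact sequence
\[0\to Z\omega\otimes L\to(Z\omega\otimes\omega G)\oplus Z(1-\omega)\to Z\to0.\]
Here complexes of $\Gamma$-modules are viewed as dg $G$-modules through $-\otimes_\Gamma(1-\omega)G$, and on them $F'$ agrees with $F$. Take $Z=\iota'N$ and put $N_i=\cHom_B(B_i,N)$. Applying $F'$, we see that $F'\iota'N$ is the homotopy pushout of the upper left part of the commutative square
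\[\begin{array}{ccc}N_i\otimes FL&\longrightarrow&F\iota N\\\downarrow&&\downarrow\\N_i\otimes B_i&\longrightarrow&N,\end{array}\]
and that the counit is the morphism to $N$ induced by this square. Hence $K'(N)$ is the cone of the induced morphism $N_i\otimes K_L\to K(N)$. In particular $K'(S_l)\simeq K(S_l)$ for $l\neq i$, and $K'(S_i)$ is the cone of $\kappa$. The space $\bigoplus_{l,m}\Hom(K_L,S_l[m])$ is one-dimensional and is spanned by $\xi\kappa$. The long exact sequence therefore gives $\delta(G,U')=\delta-1$.

(iii) We refine this frame to a cover. Let $s\in H^0(L)e_i$ be the class of the generator $e_i$ of $L^0=e_i\Gamma$. Then $\omega(H^0G)e_i=H^0(L)e_i=s\Gamma e_i$, and $s\colon e_iU\to B_i$ is an isomorphism by Lemma \ref{resolution}(a). Proposition \ref{invert} gives a classical refinement whose image contains $\End(U)$, $s$ and $s^{-1}$. This image is all of $\End(U')$, so Lemma \ref{normalise} applies.
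\end{proof}

\begin{proof}[Proof of Theorem \ref{derived}]
(a)$\Rightarrow$(b) Theorem \ref{IY} gives $H^0B\simeq\Gamma/\Gamma e\Gamma$. This algebra is finite-dimensional, and its $NK_1$ vanishes by Theorem \ref{factor}. A simple $\Gamma/\Gamma e\Gamma$-module $S$ is perfect over $\Gamma$ and right orthogonal to $\thick(e\Gamma)$, so the quotient functor does not change morphisms into its shifts. Its image in $\per B$ therefore has cohomology $S$, concentrated in degree zero. Thus $\Dfd(B)\subset\per B$.

(b)$\Rightarrow$(a) By Theorem \ref{cover} and Proposition \ref{reduce}, there is a cover $(\Gamma,U)$ of defect zero. Lemma \ref{resolution}(c) applies for every $d$, so $Q_i^m\in\add e\Gamma$ for all $m<0$. Hence the cone of the unit $\Gamma\to\iota F\Gamma$ belongs to the localising subcategory $\mathcal L$ of $\cd(\Gamma)$ generated by $e\Gamma$. On the other hand, $\iota F\Gamma$ is right orthogonal to $\mathcal L$, since $F\mathcal L=0$. Therefore $F$ induces isomorphisms
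\[\Hom_{\cd(\Gamma)/\mathcal L}(\Gamma,\Gamma[m])\simeq\Hom_{\cd(\Gamma)}(\Gamma,\iota F\Gamma[m])\simeq\Hom_{\cd(B)}(B,B[m])\]
for all $m$. The functor $\Kb(\proj\Gamma)/\thick(e\Gamma)\to\cd(\Gamma)/\mathcal L$ is fully faithful by \cite[Theorem 2.1]{Ne}. So $F$ induces a fully faithful triangle functor $\Kb(\proj\Gamma)/\thick(e\Gamma)\to\per B$. Its essential image contains $\add B$ and is closed under shifts and extensions. By Section \ref{ss:silting}, it is all of $\per B$.
\end{proof}

\section{Kn\"orrer type equivalences}\label{s:sing}

We apply Theorem \ref{derived} to singularity categories and prove Theorem \ref{main3}.

\subsection{Cluster categories and noncommutative resolutions}
The link between silting reductions and singularity categories is the following observation from \cite{KY}.

\begin{lemma}\label{link}
Let $N$ be a noetherian $k$-algebra of finite global dimension and $e\in N$ an idempotent such that $N/NeN$ is finite-dimensional. Let $B$ be a connective dg algebra with a triangle equivalence $\Kb(\proj N)/\thick(eN)\to\per B$ which sends $N$ to $B$ and induces $N/NeN\simeq H^0B$. Then $\Dfd(B)\subset\per B$ and $\Dsg(eNe)\simeq\per B/\Dfd(B)$.
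\end{lemma}

\begin{proof}
Let $\mathcal S$ be the thick subcategory of $\Db(\mod N)=\Kb(\proj N)$ generated by the simple $N/NeN$-modules. As in the proof of (a)$\Rightarrow$(b) above, these modules are sent to the simple $H^0B$-modules. So the image of $\mathcal S$ generates $\Dfd(B)$. The functor $X\mapsto Xe$ identifies $\mod eNe$ with the Serre quotient of $\mod N$ by $\mod(N/NeN)$. Hence it induces an equivalence $\Db(\mod N)/\mathcal S\simeq\Db(\mod eNe)$ by \cite[Theorem 3.2]{Mi}, and this sends $eN$ to $eNe$. Thus both categories in the statement are the quotient of $\Db(\mod N)$ by the thick subcategory generated by $\mathcal S$ and $eN$.
\end{proof}

\begin{theorem}\label{model}
\begin{itemize}
\item[(a)] Let $B$ satisfy condition {\rm(b)} of Theorem \ref{main2}. Then $\per B/\Dfd(B)$ is triangle equivalent to $\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$.
\item[(b)] Let $N$ be a noetherian semiperfect $k$-algebra of finite global dimension and $e\in N$ an idempotent. If $N/NeN$ is finite-dimensional and $NK_1(N/NeN)=0$, then $\Dsg(eNe)$ is triangle equivalent to $\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$.
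\end{itemize}
\end{theorem}

\begin{proof}
(a) Take $\Gamma$ and $e$ from Theorem \ref{derived}, put $\Lambda=e\Gamma e$, and apply Lemma \ref{link}.

(b) By \cite[Section 2]{KY}, there is a connective dg algebra $B$ with a fully faithful triangle functor $\Kb(\proj N)/\thick(eN)\to\per B$ which sends $N$ to $B$ and induces $N/NeN\simeq H^0B$. Since $N$ is semiperfect, the essential image contains $\add B$. So the functor is an equivalence. Now combine Lemma \ref{link} with (a).
\end{proof}

Let $(Q,W)$ be a quiver with potential whose Jacobian algebra $A$ is finite-dimensional. Its complete Ginzburg dg algebra $B$ is connective, with $H^0B=A$ and $\Dfd(B)\subset\per B$ \cite{KeY}. Its cluster category is $\per B/\Dfd(B)$ \cite{Am}. Following \cite{DWZ}, one calls $(Q,W)$ \emph{rigid} if $A/[A,A]$ is spanned by the vertices. This is exactly condition \eqref{Lenzing}. So Theorems \ref{factor}, \ref{derived} and \ref{model}(a) give the following result.

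\begin{corollary}\label{cluster}
Let $k$ have characteristic zero. A Jacobi-finite quiver with potential is rigid if and only if its complete Ginzburg dg algebra satisfies condition {\rm(a)} of Theorem \ref{main2}. In this case its cluster category is triangle equivalent to the singularity category of a finite-dimensional algebra.
\end{corollary}

\subsection{Quotient singularities}
For skew group algebras, condition \eqref{Lenzing} can be checked directly.

\begin{theorem}\label{quotient}
Let $k$ have characteristic zero, let $G\subset{\rm GL}_d(k)$ be a finite group acting freely on $k^d\setminus\{0\}$, and let $R=k[[x_1,\dots,x_d]]^G$. Then $\Dsg(R)\simeq\Dsg(\Lambda)$ for a finite-dimensional algebra $\Lambda$.
\end{theorem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal of $S=k[[x_1,\dots,x_d]]$. The skew group algebra $N=S\rtimes G$ is noetherian and semiperfect of global dimension $d$. For $e=|G|^{-1}\sum_gg$ we have $eNe\simeq R$. The algebra $A=N/NeN$ is finite-dimensional, since the action is free away from the origin. Its radical is the image of $\bigoplus_g\mathfrak mg$.

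Let $g\neq1$. For a linear form $v$ and $f\in S$, we have $[v,fg]=(v-g(v))fg$. As $1-g$ is invertible on linear forms, we get $\mathfrak mg\subset[N,N]$. For $f\in\mathfrak m$, the relation $fe=0$ in $A$ reads $f=-\sum_{g\neq1}fg$. Hence $\rad A\subset[A,A]$, and Lemma \ref{NK}(b) and Theorem \ref{model}(b) apply.
\end{proof}

\subsection{Surface singularities}
Let $k=\C$. By a \emph{complete normal surface singularity} we mean a complete noetherian local normal $\C$-algebra $R$ of dimension two with residue field $\C$. It is \emph{rational} if $H^1(\OO)=0$ on a resolution of $\Spec R$.

\begin{theorem}\label{surface}
For a complete normal surface singularity $R$, the following conditions are equivalent.
\begin{itemize}
\item[(a)] $R$ is rational.
\item[(b)] There is a triangle equivalence $\Dsg(R)\simeq\Dsg(\Lambda)$ for some finite-dimensional algebra $\Lambda$.
\end{itemize}
\end{theorem}

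Suppose that $R$ is rational. By \cite[Theorem 3.8]{Ar}, it is the completion of a normal affine surface $X=\Spec R_0$ at a point $x$, and we may assume that $X$ is smooth outside $x$. Let $\pi\colon Y\to X$ be the minimal resolution, and let $n$ be the number of exceptional curves. By Van den Bergh \cite[Section 3]{VdB}, there is a tilting bundle on $Y$ having $\OO_Y$ as a direct summand, and its base change to $R$ has exactly $n+1$ isomorphism classes of indecomposable summands. Let $N_0$ be its endomorphism algebra and $e$ the idempotent of $\OO_Y$.

The algebra $N=N_0\otimes_{R_0}R$ is noetherian and semiperfect, with $eNe=R$. It has finite global dimension because $Y$ is smooth. The finite $R_0$-module $N_0/N_0eN_0$ is supported at $x$. Hence
\[A=N_0/N_0eN_0\simeq N/NeN\]
is a finite-dimensional algebra with $n$ simple modules.

\begin{lemma}\label{Hodge}
We have $\rad A\subset[A,A]$.
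\end{lemma}

\begin{proof}
The space $HH_0(A)=A/[A,A]$ maps onto $HH_0(A/\rad A)=\C^n$. So it suffices to show that its dimension is at most $n$.

Since $N_0eN_0\subset eN_0e+[N_0,N_0]$, the space $HH_0(A)$ is the cokernel of $HH_0(eN_0e)\to HH_0(N_0)$. By derived Morita invariance and \cite{Ke2}, this is the pull-back map $R_0=HH_0(X)\to HH_0(Y)$. The fibres of $\pi$ have dimension at most one and $X$ is affine, so the Hodge decomposition \cite{We} reads
\[HH_0(Y)=H^0(Y,\OO_Y)\oplus H^1(Y,\Omega^1_Y).\]
The pull-back identifies $R_0$ with the first summand. Thus $HH_0(A)\simeq H^1(Y,\Omega_Y^1)$.

It is known that this space has dimension $n$ (cf.\ \cite{Wa}). We recall why its dimension is at most $n$. Let $Y'$ be the preimage of a small contractible Stein neighbourhood of $x$, chosen to retract onto the exceptional fibre. Then $H^2(Y',\C)=\C^n$, and $H^q(Y',\Omega^p)\simeq H^q(Y,\Omega^p_Y)$ for $q>0$ by relative GAGA. We have $H^1(Y',\OO)=0$ by rationality and $H^1(Y',\Omega^2)=0$ by Grauert--Riemenschneider vanishing. So in the spectral sequence
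\[E_1^{p,q}=H^q(Y',\Omega^p)\Longrightarrow H^{p+q}(Y',\C)\]
we have $E_1^{1,1}=E_\infty^{1,1}$, which is a subquotient of $\C^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
(a)$\Rightarrow$(b) Combine Lemma \ref{Hodge}, Lemma \ref{NK}(b) and Theorem \ref{model}(b).

(b)$\Rightarrow$(a) This is a Grothendieck group argument of the kind used in \cite{KK}. The group $K_0(\Dsg(\Lambda))$ is generated by the simple modules, and $K_0(\Dsg(R))=K_0(\mod R)/\mathbb Z[R]$ maps onto the divisor class group $\Cl(R)$. So $\Cl(R)$ is finitely generated. It is classical that this forces $R$ to be rational \cite{Mu}, for the following reason.

Let $\widehat Y\to\Spec R$ be a resolution and suppose that $H^1(\OO_{\widehat Y})\neq0$. By the theorem on formal functions, $H^1(\OO_Z)\neq0$ for some effective exceptional divisor $Z$. The Picard scheme of $Z$ then has positive dimension, so $\Pic Z$ is uncountable. Line bundles on $Z$ extend to all its thickenings, as $Z$ has dimension one, and hence to $\widehat Y$ by Grothendieck's existence theorem. The kernel of $\Pic\widehat Y\to\Cl(R)$ is generated by the exceptional curves. Thus $\Cl(R)$ is uncountable, a contradiction.
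\end{proof}

\end{document}
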